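\documentclass[12pt,a4paper]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm, hyperref}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{con}{Conjecture}

\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Knaster's conjecture up to a logarithmic factor for well-conditioned sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Knaster's conjecture is true up to a logarithmic factor for sets of unit vectors whose Gram matrix has bounded condition number. No symmetry of the set is needed. In particular, if $d\ge C(m+k)\ln(m+k)$, then every continuous map $S^{d-1}\to\mathbb R^k$ sends the endpoints of some $m$ mutually orthogonal diameters to one point. The classical theorem of Yang requires $d>km$, and $d\ge m+k$ is necessary.
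\end{abstract}

\maketitle

\section{Introduction}

Knaster~\cite{kna} asked whether the following statement is true.

\begin{con}
\label{knaster}
Let $x_1,\ldots,x_m\in S^{d-1}$, and let $f:S^{d-1}\to\R^k$ be continuous. If $d\ge m+k-1$, then some $\rho\in SO(d)$ satisfies
\begin{equation}
\label{equal}
f(\rho x_1)=f(\rho x_2)=\dots=f(\rho x_m).
\end{equation}
\end{con}

A linear projection shows that the bound on $d$ cannot be lowered for any affinely independent set. The conjecture is false in general, see~\cite{babo} for vector-valued maps and~\cite{kasha,hiri} for functions.

The positive results mostly rely on symmetry. Volovikov~\cite{vol} treated orbits of $p$-tori, and Karasev and Volovikov~\cite{kavo} such orbits with a point removed, in both cases with the conjectured dimension for $k\le 2$. For general $k$ a subset of an orbit with $q$ points is handled in dimension about $kq$. Bukh and Karasev~\cite{buka} applied this to non-equatorial triangles and to maps defined on a Euclidean space. They also showed that $p$-tori cannot reach all sets, even approximately, and noted that other $p$-groups give no explicit bound.

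The right order of $d$ has been unknown even for orthonormal vectors. For $k=1$ the conjecture holds for them by the theorem of Kakutani, Yamabe and Yujob\^o~\cite{yaya}. For general $k$, Yang~\cite{yang} proved that $d=km+1$ is enough, even if the points $-x_j$ are added to the set. The question about the least $d$ is raised again by Basu and Kundu~\cite{baku}, who improve the bound for prime $m$. All the bounds for this problem known to us grow roughly as the product $km$, while Conjecture~\ref{knaster} predicts the sum.

Here we prove that the sum is correct up to a logarithm, and that symmetry can be replaced by a quantitative form of linear independence.

\begin{defn}
Let $0<\lambda\le 1\le\Lambda$. We say that unit vectors $x_1,\ldots,x_m$ have \emph{spectrum in $[\lambda,\Lambda]$} if all eigenvalues of their Gram matrix lie in this interval. One can always take $\Lambda=m$.
\end{defn}

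Throughout, $m\ge 2$, $k\ge1$, and $C$ denotes positive absolute constants.

\begin{thm}
\label{sum}
Let $x_1,\ldots,x_m\in S^{d-1}$ have spectrum in $[\lambda,\Lambda]$, and put $\kappa=\Lambda/\lambda$. If
$$
d\ge C\kappa(m+k)\ln\bigl(\kappa(m+k)\bigr),
$$
then for every continuous $f:S^{d-1}\to\R^k$ some $\rho\in SO(d)$ satisfies~\eqref{equal}.
\end{thm}

\begin{thm}
\label{product}
The same conclusion holds, whatever $\Lambda$ is, if
$$
d\ge C\,\frac{km}{\lambda}\ln\frac{km}{\lambda}.
$$
\end{thm}

Theorem~\ref{fiber} below gives more: the common value in~\eqref{equal} is also taken at the points $-\rho x_j$, and one value serves all sets with the given parameters. Let us list three consequences.

\begin{itemize}
\item If $d\ge C(m+k)\ln(m+k)$, then every continuous map $S^{d-1}\to\R^k$ is constant on the $2m$ endpoints of some $m$ mutually orthogonal diameters. A linear projection shows that $d\ge m+k$ is necessary, so the least dimension in Yang's theorem is determined up to a logarithmic factor.

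\item If $m+k\le d/(C\ln d)$, then the conclusion of Conjecture~\ref{knaster} holds for almost all sets. Indeed, $m$ independent uniform points of $S^{d-1}$ have spectrum in $[1/2,2]$ with probability at least $1-e^{-d/C}$.

\item Let $k=1$, $0<\epsilon<1$ and $d\ge Cm\epsilon^{-2}\ln(m/\epsilon)$. Then \emph{any} $m$ points of $S^{d-1}$ can be moved by at most $2\epsilon$ each so that the conclusion of Conjecture~\ref{knaster} holds for all $f$. It suffices to replace $x_j$ by $\sqrt{1-\epsilon^2}\,x_j+\epsilon e_j$, where the $e_j$ are orthonormal and orthogonal to the given points.
\end{itemize}

Some dependence on the spectrum is unavoidable in Theorem~\ref{sum}. If $m$ points lie on a great circle and $k(m-1)>2d-3$, then a generic map is a counterexample by the well-known dimension count. By compactness it remains a counterexample for all nearby sets, and these include linearly independent sets when $m\le d$. We do not know whether the logarithm is needed, and we prove nothing about linearly dependent sets other than those of the form $\{\pm x_j\}$.

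The topological part of the proof is a variant of the Borsuk--Ulam argument with a binary tree from Gromov's proof of the waist theorem~\cite{gro,mem}. It puts into one fiber of $f$ all endpoints of a random walk that can move in all but $2k+1$ directions. Random walks were used to study fibers of holomorphic maps by Klartag~\cite{kla}. We then choose $m$ paths of the walk whose endpoints have the required Gram matrix. The passage from approximate to exact inner products uses Fourier estimates of the kind familiar from Falconer's distance problem~\cite{masj,ioma}. Those estimates give continuity of the density of the Gram matrix. The additional difficulty here is to make this density positive at a prescribed point.

\section{Trees in the fibers of a continuous map}
\label{trees}

Fix $m,k,\lambda,\Lambda$ and put
\begin{equation}
\label{param}
M=\frac{\min\{\Lambda(m+k),\,km\}}{\lambda},\qquad K=\lceil C_1M\rceil,\qquad L=K-2k-1.
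\end{equation}
Here $C_1$ is a sufficiently large absolute constant. Note that $M\ge\max\{2,(m+k)/2,1/\lambda\}$. So we may assume that $K$ exceeds any given absolute multiple of $m+k$ and of $1/\lambda$, and we do so without further mention. In particular, $L\ge 0.99K$.

Choose in $\R^d$ several mutually orthogonal subspaces of dimension $K$, called \emph{blocks}. We identify each of them with $\R^K$. A \emph{schedule} is an infinite sequence of pairs $(B_s,\delta_s)$, where $B_s$ is a block, the \emph{step} $\delta_s$ is positive, and $\sum_s\delta_s<\infty$.

We consider words in the letters $+$ and $-$. Infinite words are called \emph{paths}. The letters of a word are divided into consecutive groups of $L$, and the $s$-th group is called the $s$-th \emph{sweep}.

\begin{defn}
A \emph{tree} for a given schedule assigns a unit vector $e_\sigma$ to every nonempty finite word $\sigma$, so that $e_{\sigma+}=-e_{\sigma-}$ for all $\sigma$, and so that the following holds along every path. Let $\zeta_s$ be the sum of the $L$ vectors $e_\sigma$ over the initial segments $\sigma$ ending in the $s$-th sweep. Then these $L$ vectors lie in $B_s$, are mutually orthogonal, and are orthogonal to the current position $\sum_{i<s}\delta_i\zeta_i$. The point $x=\sum_s\delta_s\zeta_s$ is the \emph{endpoint} of the path.
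\end{defn}

Thus $|\zeta_s|^2=L$, and all endpoints have the same length:
\begin{equation}
\label{length}
|x|^2=L\sum_s\delta_s^2 .
\end{equation}

\begin{lem}
\label{bu}
For every continuous $F:\R^d\to\R^k$ and every schedule there exist a tree and a point $c\in\R^k$ such that $F(x)=F(-x)=c$ for all endpoints $x$.
\end{lem}

\begin{proof}
First consider only the words of length at most $T=sL$. The choices of unit vectors $e_\sigma$ in the prescribed blocks with $e_{\sigma+}=-e_{\sigma-}$ form the manifold $X=(S^{K-1})^{2^T-1}$. Let $P$ be the automorphism group of the binary tree of depth $T$. It has order $2^{2^T-1}$ and acts on $X$ by permuting the vectors. The action is free, since a nontrivial automorphism exchanges some pair of siblings. Each word of length $T$ determines a position $\sum_{i\le s}\delta_i\zeta_i$, which we call a leaf.

For each nonempty word $\sigma$ define $\Phi_\sigma\in\R^{2k}\oplus\R^L=\R^{K-1}$ as follows. Its first component is the sum of $(F(x),F(-x))$ over the leaves $x$ descending from $\sigma$, minus the same sum for the sibling of $\sigma$. Its second component lists the inner products of $e_\sigma$ with the preceding vectors of its sweep and with the position at the start of the sweep, padded with zeros. Then $\Phi_{\sigma+}=-\Phi_{\sigma-}$, and $\Phi=(\Phi_\sigma)$ is a $P$-equivariant map to a representation of dimension $\dim X$. Also let $\Psi\in\R^k$ be the sum of $F(x)-F(-x)$ over all leaves.

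Let $Z_2$ act on $S^k\times X$ antipodally on every sphere. This action commutes with $P$. It changes the sign of $\Psi$, and acts linearly on $\Phi_\sigma$ by exchanging the two halves of the first component. Hence $(\Phi,\Psi)$ is a section of a vector bundle $\eta\oplus\ell^{\oplus k}$ over the closed manifold
$$
Y=(S^k\times X)/(Z_2\times P).
$$
Here $Y$ fibers over $\R P^k$ with fiber $X/P$, and $\ell$ is the pullback of the tautological line bundle. The rank of the bundle equals $\dim Y$.

The class $w_1(\ell)^k$ is Poincar\'e dual to a fiber. Over a fiber, $\eta$ has the section given by the first $K-1$ coordinates of the vectors $e_\sigma$. Its zeros in $X$ are nondegenerate, and there are $2^{2^T-1}$ of them, so they form one orbit. Therefore the top Stiefel--Whitney class of $\eta\oplus\ell^{\oplus k}$ is nonzero, and $(\Phi,\Psi)$ vanishes somewhere. At such a point all the orthogonality conditions hold. Going up from the leaves, we see that $(F(x),F(-x))$ is the same for all leaves, and $\Psi=0$ gives $F(x)=F(-x)$.

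Now let $s\to\infty$ along a subsequence for which every $e_\sigma$, and the common value of $F$, converge. The limit is a tree. Since $\sum\delta_s<\infty$, the leaves on any fixed path converge to its endpoint in the limit tree, and the claim follows by continuity.
\end{proof}

\section{Random paths in a tree}
\label{random}

We have no control over the tree given by Lemma~\ref{bu}, so the lemmas of this section are stated for arbitrary trees. The norm of a matrix is the operator norm, and inequalities between symmetric matrices are understood in the positive semidefinite order.

Suppose that the letters of a sweep are chosen uniformly at random. Its vectors are orthonormal, and each is determined up to sign by the preceding letters. So $\cosh t\le e^{t^2/2}$ and Bessel's inequality give, conditionally on the past,
\begin{equation}
\label{subg}
\E e^{\langle a,\zeta_s\rangle}\le e^{|a|^2/2}\qquad\text{for all } a.
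\end{equation}

We use the following form of the Brascamp--Lieb inequality~\cite[Theorem~1(i)]{cdp}. If $g_1,\ldots,g_m$ are jointly Gaussian vectors, each of them standard, and their joint covariance matrix is at most $pI$, then for nonnegative functions $h_j$
\begin{equation}
\label{holder}
\E\prod_j h_j(g_j)\le\prod_j\bigl(\E h_j(g_j)^p\bigr)^{1/p}.
\end{equation}

The first lemma says that $m$ paths can be correlated almost at will, while each of them remains uniform.

\begin{lem}
\label{couple}
There is $S=S(K)$ with the following property. Let a schedule contain $S$ consecutive sweeps with equal steps in a block not used before. Fix a tree, $m$ words ending just before these sweeps, and a symmetric $m\times m$ matrix $Q$ with unit diagonal and eigenvalues in $[\lambda/2,2\Lambda]$. Given continuations of the words through these sweeps, let $\xi$ be the $K\times m$ matrix whose column $\xi_j$ is $S^{-1/2}\sum\zeta_s$ for the $j$-th continuation, so that $|\xi_j|^2=L$.

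Then one can jointly choose random continuations and a random $K\times m$ matrix $g$ with independent $N(0,Q)$ rows so that:
\begin{itemize}
\item[(a)] each continuation is uniformly distributed, and for $Q=I$ the $m$ pairs formed by a continuation and the corresponding column of $g$ are independent;
\item[(b)] with probability at least $1/2$,
$$
\|(\xi-g)Q^{-1/2}\|\le\frac{\sqrt K}{100}\qquad\text{and}\qquad \frac56\,Q\le\frac{\xi^T\xi}{L}\le\frac76\,Q .
$$
\end{itemize}
\end{lem}

\begin{proof}
Consider a uniform continuation of the $j$-th word. Complete the vectors of each sweep to an orthonormal basis of the block by $2k+1$ further vectors, and give these independent random signs. Let $\Delta_j$ be $S^{-1/2}$ times the sum of all the added signed vectors. Then $\sqrt S(\xi_j+\Delta_j)$ is a sum of $S$ martingale differences of length $\sqrt K$, each with conditional covariance $I$. By Lindeberg's proof of the central limit theorem, the law of $\xi_j+\Delta_j$ tends to $N(0,I)$ as $S\to\infty$, uniformly over all trees and starting words. So for large $S$ there is a coupling with a standard Gaussian vector $g_j$ in which $|\xi_j+\Delta_j-g_j|\le 1/K$ with probability at least $1-1/(20K)$.

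Now choose $g$ first. Then, independently for each $j$, choose the continuation and $\Delta_j$ from their conditional law given the column $g_j$. This gives (a). Moreover, $\|\xi+\Delta-g\|\le1$ with probability at least $0.95$, where $\Delta$ has columns $\Delta_j$.

We claim that
\begin{equation}
\label{delta}
\|\Delta\|^2\le C\min\{km,\Lambda(m+k)\}=C\lambda M
\end{equation}
with probability at least $0.9$. The bound $Ckm$ follows from $\E|\Delta_j|^2=2k+1$ and Markov's inequality.

For the other bound, let $\Gamma_j$ be the covariance of $\Delta_j$ given the $j$-th continuation. Then $0\le\Gamma_j\le I$, $\tr\Gamma_j=2k+1$, and $\E e^{\langle a,\Delta_j\rangle}\le\E e^{\langle a,\Gamma_ja\rangle/2}$. Averaging over a standard Gaussian vector $a$ gives
\begin{equation}
\label{gamma}
\E_a e^{\langle a,\Gamma_ja\rangle/4}=\det(I-\Gamma_j/2)^{-1/2}\le 4^k,\qquad\text{and hence}\qquad \E e^{|\Delta_j|^2/4}\le4^k .
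\end{equation}
Put $p=\|Q\|\in[1,2\Lambda]$. Write a unit vector $c\in\R^m$ as $c'+c''$, where $c'$ keeps the coordinates with $c_j^2\le1/p$. Apply~\eqref{holder} to the conditional expectations given $g_j$, and use Jensen's inequality. For $t=(2p)^{-1/2}$ we obtain
$$
\E e^{t\langle a,\Delta c'\rangle}\le\prod_j\Bigl(\E e^{p\,c_j'^2\langle a,\Gamma_ja\rangle/4}\Bigr)^{1/p}\le\prod_j\Bigl(\E e^{\langle a,\Gamma_ja\rangle/4}\Bigr)^{c_j'^2}.
$$
Averaging over $a$, by H\"older's inequality and~\eqref{gamma} we get $\E e^{|\Delta c'|^2/(4p)}\le4^k$. The same bound holds for $c''$ by convexity and~\eqref{gamma}, because $\sum_j|c_j''|\le\sqrt p$. Hence $\E e^{|\Delta c|^2/(16p)}\le4^k$. A union bound over a $1/2$-net of at most $5^m$ unit vectors gives $\|\Delta\|^2\le Cp(m+k)$ with probability at least $0.9$. This proves~\eqref{delta}.

Consequently $\|(\xi-g)Q^{-1/2}\|^2\le CM\le 10^{-4}K$ with probability at least $0.85$. The matrix $gQ^{-1/2}$ is standard Gaussian, so with probability at least $0.9$ its singular values differ from $\sqrt K$ by at most $\sqrt m+3\le\sqrt K/100$, see~\cite[Theorem~II.13]{dasz}. On both events the singular values of $\xi Q^{-1/2}$ lie in $[0.98\sqrt K,1.02\sqrt K]$, and (b) follows.
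\end{proof}

\begin{defn}
A random vector $w\in\R^K$ is \emph{diffuse} if $w=\sum_{s\ge1}2^{-s/2}\zeta_s$, where the $\zeta_s$ are adapted to some filtration, have $|\zeta_s|^2=L$, and satisfy~\eqref{subg} conditionally on the past.
\end{defn}

The next lemma is a standard estimate for measures of dimension greater than $K/2$. We need it with explicit constants.

\begin{lem}
\label{osc}
Let $(w,a)$ and $(w',a')$ be independent pairs, where $w,w'$ are diffuse and $a,a'$ are complex random variables with $|a|,|a'|\le1$. Then
$$
\bigl|\E\, aa'e^{it\langle w,w'\rangle}\bigr|\le e^{11K}|t|^{-K/6}\qquad\text{for all } t\ne0 .
$$
\end{lem}

\begin{proof}
Let $w_s$ be the $s$-th partial sum of $w$. The triangle inequality gives $|w-w_s|^2\le6\cdot2^{-s}K$ for $s\ge0$. Expanding the square and using~\eqref{subg}, we get for any $y\in\R^K$
$$
\E e^{-2^{s-2}|w_s-y|^2}\le e^{-L/4}\,\E e^{-2^{s-3}|w_{s-1}-y|^2}\le\dots\le e^{-sL/4}.
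$$
For $\theta\ge1$ choose $s$ with $2^s\le\theta<2^{s+1}$. Since $|w-y|^2\ge\frac12|w_s-y|^2-|w-w_s|^2$ and $L/(4\ln2)\ge K/3$,
\begin{equation}
\label{ball}
\E e^{-\theta|w-y|^2/2}\le e^{3K-sL/4}\le e^{4K}\theta^{-K/3}.
\end{equation}

We may assume $t\ge2$. Put $h(y)=\E\, ae^{|w|^2/2}e^{it\langle w,y\rangle}$. Let $g$ be an independent standard Gaussian vector, with density $\varphi$. The expectation in the lemma equals $\E\, a'h(w'+g/t)$. We have
$$
\frac{t^2}{2}|y-w'|^2\ge\frac{t^2}{4}|y-w'|^2+\frac{|y|^2}{2}-6K,
$$
so by~\eqref{ball} the density of $w'+g/t$ is at most $e^{11K}t^{K/3}\varphi$. If $\tilde w$ is an independent copy of $w$, then again by~\eqref{ball}
$$
\int|h|^2\varphi\,dy\le e^{6K}\,\E e^{-t^2|w-\tilde w|^2/2}\le e^{10K}t^{-2K/3}.
$$
Thus $\E|h(w'+g/t)|^2\le e^{21K}t^{-K/3}$, and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

The last lemma turns approximate solutions into exact ones. Put $D=\binom m2$, and let $\varphi_\tau$ be the density of $N(0,\tau)$ on the line.

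\begin{lem}
\label{smooth}
Let $\nu_1,\ldots,\nu_m$ be measures with total masses in $[1/2,1]$. For each pair $e=\{j,l\}$ let $A_e$ be a function of the $j$-th and $l$-th variables with $|A_e|\le3$. Assume that
\begin{equation}
\label{decay}
\left|\iint aa'e^{itA_e}\,d\nu_j\,d\nu_l\right|\le|t|^{-K/24}\qquad\text{for } |t|\ge K^8,
\end{equation}
whenever $a$ depends only on the $j$-th variable, $a'$ only on the $l$-th, and $|a|,|a'|\le1$. Put $\nu=\nu_1\times\dots\times\nu_m$, $\tau_0=K^{-32}$, and
$$
p_\tau(b)=\int\prod_e\varphi_\tau(A_e-b_e)\,d\nu,\qquad b\in\R^D .
$$
If $p_{\tau_0}(0)\ge\frac12\|p_{\tau_0}\|_\infty$, then $0$ lies in the support of the distribution of $A=(A_e)$.
\end{lem}

\begin{proof}
Let $0<\tau\le\tau_0$ and $T=\tau^{-1/4}\ge K^8$. Fix $e=\{j,l\}$. As a function of $b_e$,
$$
p_\tau(b)=\frac1{2\pi}\int e^{-itb_e-\tau t^2/2}\,\Theta(t)\,dt,\qquad
\Theta(t)=\int e^{itA_e}\prod_{e'\ne e}\varphi_\tau(A_{e'}-b_{e'})\,d\nu .
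$$
Let $p'$ be the integral of $\prod_{e'\cap e=\emptyset}\varphi_\tau(A_{e'}-b_{e'})$ over the $m-2$ variables other than $j$ and $l$. Fix these variables and apply~\eqref{decay}, absorbing in $a$ and $a'$ the $2(m-2)$ factors that involve $j$ or $l$. This gives
$$
|\Theta(t)|\le|t|^{-K/24}(2\pi\tau)^{-(m-2)}p'\qquad\text{for } |t|\ge T.
$$
Next, integrate $p_\tau$ over $[-4,4]$ in each of the $2m-3$ coordinates $b_{e'}$ with $e'\cap e\neq\emptyset$. Since $|A_{e'}|\le3$, the result is at least $\frac14\,2^{-(2m-3)}p'$. Hence $p'\le16^{2m}\|p_\tau\|_\infty$, and
\begin{equation}
\label{high}
|\Theta(t)|\le|t|^{-K/24}\,\tau^{-2m}\,\|p_\tau\|_\infty\qquad\text{for } |t|\ge T .
\end{equation}

Fix a smooth function $0\le\chi\le1$ equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Split $\partial^2p_\tau/\partial b_e^2$ using the multipliers $\chi(t/T)$ and $1-\chi(t/T)$. The first part is the convolution of $p_\tau$, in the variable $b_e$, with a kernel of $L^1$-norm at most $CT^2$. By~\eqref{high}, the second part is at most $T^{3-K/24}\tau^{-2m}\|p_\tau\|_\infty\le\|p_\tau\|_\infty$, because $K\ge300m$. The heat equation now gives
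$$
\left\|\frac{\partial p_\tau}{\partial\tau}\right\|_\infty\le CD\tau^{-1/2}\|p_\tau\|_\infty .
$$
Since $D\sqrt{\tau_0}\le K^{-14}$, Gronwall's inequality yields $\|p_\tau-p_{\tau_0}\|_\infty\le\frac1{10}\|p_{\tau_0}\|_\infty$ for all $\tau\le\tau_0$. So $p_\tau(0)$ stays away from zero as $\tau\to0$. It would tend to zero if the support of the distribution of $A$ missed the origin.
\end{proof}

\section{Reformulation}

Theorems~\ref{sum} and~\ref{product} are special cases of a statement about a single fiber.

\begin{thm}
\label{fiber}
Let $M$ be as in~\eqref{param} and let $d\ge CM\ln M$. For every continuous $f:S^{d-1}\to\R^k$ there exists $c\in\R^k$ with the following property. For every symmetric $m\times m$ matrix $G$ with unit diagonal and eigenvalues in $[\lambda,\Lambda]$, the set
$$
Z=\{x\in S^{d-1}: f(x)=f(-x)=c\}
$$
contains $m$ vectors with Gram matrix $G$.
\end{thm}

Indeed, $M\le\kappa(m+k)$ and $M\le km/\lambda$. Two $m$-tuples with the same Gram matrix differ by an orthogonal transformation, which can be taken in $SO(d)$ because $m<d$.

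The set $Z$ is compact. So it is enough to find in it $m$-tuples whose Gram matrices are arbitrarily close to $G$. This is done in the two remaining sections.

\section{Proof of Theorem~\ref{fiber}: the approximate configuration}
\label{approx}

\subsection*{The schedule}
Put $R=\lceil2500\ln K\rceil$. By the assumption on $d$ we can choose $2R+1$ blocks $U_1,\ldots,U_R$, $V_1,\ldots,V_R$, $W$. Let $S$ be as in Lemma~\ref{couple}, and put
$$
\alpha=K^{-2},\qquad\beta=K^{-41},\qquad\gamma=K^{-76},\qquad s_0=\lceil32\log_2K\rceil,
$$
$$
a_r=2^{-r}h,\qquad E_r=\sqrt m\,(63/64)^{(r-1)/2},\qquad\epsilon_r=\frac{E_r}{16L}.
$$
The number $h$ is specified below. The schedule has five stages.
\begin{itemize}
\item[I.] For $r=1,\ldots,R$, a round of $S$ sweeps in $U_r$ with step $\alpha S^{-1/2}$.
\item[II.] For $r=1,\ldots,R$, a round of $S$ sweeps in $V_r$ with step $(a_r/(LS))^{1/2}$.
\item[III.] For $s=1,\ldots,s_0$, one sweep in $W$ with step $\beta2^{-s/2}$.
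\item[IV.] For $r=1,\ldots,R$, one sweep in $U_r$ with step $\gamma\epsilon_r$.
\item[V.] For each $s>s_0$, one sweep in $W$ with step $\beta2^{-s/2}$.
\end{itemize}
We choose $h$ so that the endpoints have length $1$. By~\eqref{length}, $|h-1|\le K^{-2}$.

Apply Lemma~\ref{bu} to $F(x)=|x|f(x/|x|)$, $F(0)=0$. We obtain a point $c$ and a tree whose endpoints all lie in $Z$. Neither of them depends on $G$. Write the endpoint of a path as
$$
x=\alpha y+x'+\beta w+\gamma z,
$$
where the four terms come from stage I, from stage II, from stages III and V, and from stage IV, respectively. Here $y=\sum_ry^r$ with $y^r\in U_r$, and $z=\sum_r\epsilon_r\zeta^r$, where $\zeta^r\in U_r$ is the sum of the vectors of the $r$-th sweep of stage IV. Note that $|w|^2=L$ and $|z|^2\le m/(4L)\le1$.

We now construct $m$ paths, and mark the objects belonging to the $j$-th path with the index $j$. Stage II will bring the Gram matrix very close to $G$. Stages I and IV will add to its entries independent errors with a known density that is largest at zero. Stages III and V will supply the estimate~\eqref{decay}.

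\subsection*{Stages I and II}
In each round of these stages we continue the $m$ words by Lemma~\ref{couple}, using fresh randomness. Call a round \emph{successful} if the event in part (b) of the lemma occurs. In stage I we use $Q=I$. In stage II we also use $Q=I$ if some earlier round has failed. Otherwise we proceed as follows.

Before the $r$-th round of stage II, let $H_r$ be the matrix with diagonal entries $2a_r$ whose off-diagonal entries are $G_{jl}$ minus the inner products of the current positions. We maintain the inequalities
\begin{equation}
\label{inv}
-\frac{a_r}2\,G\le H_r-2a_rG\le\frac{a_r}2\,G .
\end{equation}
For $r=1$, the matrix $H_1-hG$ equals $(1-h)(G-I)$ minus the off-diagonal part of $(\alpha^2\langle y_j,y_l\rangle)$. As stage I was successful, its norm is at most $mK^{-2}+\alpha^2RL\le1/K\le\lambda h/4$. So~\eqref{inv} holds for $r=1$.

Given~\eqref{inv}, use $Q=H_r/a_r-G$. This matrix has unit diagonal and satisfies $\frac12G\le Q\le\frac32G$, so Lemma~\ref{couple} applies. We get $H_{r+1}=H_r-a_r\xi^T\xi/L$, that is,
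$$
H_{r+1}-2a_{r+1}G=a_r\bigl(Q-\xi^T\xi/L\bigr).
$$
If the round is successful, this implies~\eqref{inv} for $r+1$.

All $2R$ rounds are successful with probability at least $4^{-R}$. In that case $H_{R+1}$ is positive semidefinite with diagonal entries $a_R$, and therefore
\begin{equation}
\label{close}
\bigl|\alpha^2\langle y_j,y_l\rangle+\langle x_j',x_l'\rangle-G_{jl}\bigr|\le a_R\le K^{-97}\qquad(j\ne l).
\end{equation}

\subsection*{Stages III and IV}
Fix $j$. Let $\omega_j$ be any choice of the letters of stage III for the $j$-th word, and let $u_j=(u_{jl})_{l\ne j}\in[-1,1]^{m-1}$. We describe a rule that chooses the letters of stage IV so as to make $\langle y_l,z_j\rangle$ close to $u_{jl}$ for all $l\ne j$.

Let $Y^r$ be the matrix with columns $y_l^r$, $l\ne j$. Let $g^r$ be the Gaussian matrix of the $r$-th round of stage I with its $j$-th column deleted. Define the residuals
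$$
v_1=u_j,\qquad v_{r+1}=v_r-\epsilon_r(Y^r)^T\zeta_j^r .
$$
Put $\hat v_r=v_r/|v_r|$, taking a fixed unit vector if $v_r=0$. In the $r$-th sweep of stage IV choose every letter so that $\langle e_\sigma,g^r\hat v_r\rangle\ge0$, breaking ties in favour of $+$. Call the pair $(\omega_j,u_j)$ \emph{good} if
$$
\langle\zeta_j^r,g^r\hat v_r\rangle\ge L/2\qquad\text{for all } r=1,\ldots,R .
$$

Suppose that stage I was successful and the pair is good. Then $\|Y^r-g^r\|\le\sqrt K/100$ and $\|Y^r\|\le2\sqrt L$. So $\langle\zeta_j^r,Y^r\hat v_r\rangle\ge L/4$ and $|(Y^r)^T\zeta_j^r|\le2L$, which gives
$$
|v_{r+1}|^2\le|v_r|^2-\frac{|v_r|E_r}{32}+\frac{E_r^2}{64}.
$$
The right side is convex in $|v_r|$, and is at most $E_{r+1}^2$ when $|v_r|=0$ or $|v_r|=E_r$. By induction $|v_r|\le E_r$ for all $r$. Hence
\begin{equation}
\label{target}
\bigl|\langle y_l,z_j\rangle-u_{jl}\bigr|\le E_{R+1}\le K^{-19}\qquad(l\ne j).
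\end{equation}

Let us show that a fixed pair $(\omega_j,u_j)$ is good with high probability. Here we do \emph{not} condition on the success of any round. By Lemma~\ref{couple}(a), $g^r$ is a standard Gaussian matrix, independent of the earlier rounds together with the $j$-th continuation in round $r$. In every later round of stages I and II, the letters of the $j$-th word are uniform conditionally on all that happened before. So $g^r$ is independent of the data consisting of the rounds $1,\ldots,r-1$ of stage I and the whole $j$-th word up to the end of stage II.

These data determine $\hat v_r$ and the $j$-th word up to the start of the $r$-th sweep of stage IV. Given them, $g^r\hat v_r$ is a standard Gaussian vector. The vectors of the sweep are orthonormal, and each is determined up to sign by the preceding letters. Therefore $\langle\zeta_j^r,g^r\hat v_r\rangle$ is a sum of the absolute values of $L$ independent standard normal variables. By Gaussian concentration it is less than $L/2$ with probability at most $e^{-K/30}$. Thus the pair fails to be good with probability at most $Re^{-K/30}$.

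Give the pairs $(\omega_j,u_j)$ the uniform probability measure. By Markov's inequality, the probability that for some $j$ the pairs that are not good have measure greater than $1/(10m)$ is at most
$$
10m^2Re^{-K/30}<4^{-R}.
$$
So we can, and do, \emph{fix} an outcome of stages I and II for which all rounds are successful and, for every $j$, the good pairs have measure at least $1-1/(10m)$. From now on~\eqref{close} holds, and~\eqref{target} holds for all good pairs.

\section{Proof of Theorem~\ref{fiber}: the exact configuration}

Independently for each $j$, choose $\omega_j$, $u_j$ and the letters of stage V uniformly at random, and choose the letters of stage IV by the rule above. This determines an endpoint $x_j\in Z$. Let $\nu_j$ be the restriction of this probability measure to the event that $(\omega_j,u_j)$ is good. For $e=\{j,l\}$ put
$$
A_e=\frac{\langle x_j,x_l\rangle-G_{jl}}{\alpha\gamma}.
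$$
It remains to show that $0$ lies in the support of the distribution of $A$, and we do this by checking the hypotheses of Lemma~\ref{smooth}.

Since the blocks are orthogonal and $\alpha\gamma=K^{-78}$,
\begin{equation}
\label{expand}
A_e=\eta_e+\langle y_l,z_j\rangle+\langle y_j,z_l\rangle+K^{-74}\langle z_j,z_l\rangle+K^{-4}\langle w_j,w_l\rangle .
\end{equation}
Here the vectors $y_j$ and the numbers $\eta_e$ are fixed, and $|\eta_e|\le K^{-19}$ by~\eqref{close}. By~\eqref{target}, $|A_e|\le3$ for good pairs. Write
$$
w_j=w_j^0+2^{-s_0/2}\tilde w_j,
$$
where $w_j^0$ comes from stage III and depends only on $\omega_j$. Before the restriction to good pairs, $w_j$ is diffuse. Also, $\tilde w_j$ is diffuse conditionally on $(\omega_j,u_j)$.

\subsection*{The estimate~\eqref{decay}}
The indicators of goodness, and the factors of $e^{itA_e}$ coming from the first three terms of~\eqref{expand}, can be absorbed in $a$ and $a'$.

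Let $K^8\le|t|\le K^{72}$. The vectors $z_j,z_l$ have $RK\le K^2$ coordinates, each of absolute value at most $1$. Expand $\exp(itK^{-74}\langle z_j,z_l\rangle)$ in a power series in these coordinates. Every monomial is a function of the $j$-th variable times a function of the $l$-th, both bounded by $1$. The absolute values of the coefficients sum to at most $\exp(1)$. Applying Lemma~\ref{osc} to each term, we bound the integral in~\eqref{decay} by
$$
e^{11K+1}\bigl(|t|K^{-4}\bigr)^{-K/6}\le e^{12K}|t|^{-K/12}.
$$

Let $|t|>K^{72}$. Condition on $(\omega_j,u_j)$ and $(\omega_l,u_l)$, which fixes $z_j$ and $z_l$. The only term of~\eqref{expand} that still depends on both variables is $K^{-4}2^{-s_0}\langle\tilde w_j,\tilde w_l\rangle$. Since $|t|K^{-4}2^{-s_0}\ge|t|^{1/2}/2$, Lemma~\ref{osc} again gives the bound $e^{12K}|t|^{-K/12}$.

For $|t|\ge K^8$ this bound is at most $|t|^{-K/24}$, so~\eqref{decay} holds.

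\subsection*{The value $p_{\tau_0}(0)$}
We have $|w_j^0|,|w_j|\le\sqrt K$ and $|w_j-w_j^0|\le\sqrt{6K}\,K^{-16}$. So for good pairs, \eqref{target} and~\eqref{expand} give
$$
|A_e-B_e|\le\epsilon_0:=9K^{-19},\qquad\text{where}\quad B_e=u_{jl}+u_{lj}+K^{-4}\langle w_j^0,w_l^0\rangle .
$$
The last term of $B_e$ is at most $K^{-3}$ in absolute value and depends only on $\omega_j,\omega_l$. In the following expectations we use the unrestricted probability measure. Given $\omega_1,\ldots,\omega_m$, the $D$ variables $B_e$ are independent. Each has the triangular density $\frac14\max\{2-|s|,0\}\le\frac12$, shifted by at most $K^{-3}$.

Let $\varphi^+(s)$ and $\varphi^-(s)$ be the maximum and the minimum of $\varphi_{\tau_0}$ on $[s-\epsilon_0,s+\epsilon_0]$. Since $\sqrt{\tau_0}=K^{-16}$,
$$
1-8K^{-3}\le\int\varphi^-\le1\le\int\varphi^+\le1+8K^{-3}.
$$
As $D\le K^2$, for every $b\in\R^D$ we obtain
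$$
p_{\tau_0}(b)\le\E\prod_e\varphi^+(B_e-b_e)\le2^{-D}(1+8K^{-3})^D\le1.1\cdot2^{-D}.
$$
Similarly, the triangular density is at least $\frac12(1-|s|/2)$ and $\int|s|\varphi^-(s)\,ds\le K^{-16}$, so
$$
\E\prod_e\varphi^-(B_e)\ge2^{-D}(1-9K^{-3})^D\ge0.9\cdot2^{-D}.
$$
From the last expectation we must remove the outcomes in which some pair $(\omega_j,u_j)$ is not good. Given $\omega_1,\ldots,\omega_m$ and $u_j$, the variables $B_e$ are still independent with densities at most $\frac12$. Hence the outcomes in which $(\omega_j,u_j)$ is not good contribute at most $2^{-D}/(10m)$. Summing over $j$, we conclude that
$$
p_{\tau_0}(0)\ge0.8\cdot2^{-D}\ge\tfrac12\|p_{\tau_0}\|_\infty .
$$

By Lemma~\ref{smooth}, there are $m$-tuples of points of $Z$ whose Gram matrices are arbitrarily close to $G$. Since $Z$ is compact, Theorem~\ref{fiber} is proved.

\end{document}
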